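# The assignment problem with real costs in Õ(n^{2.5}) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized strongly polynomial algorithm that finds a minimum-cost perfect matching for an n × n matrix of arbitrary real costs in O(n^{2.5} log⁵ n) expected time. The best previous bound was O(n³), which dates from 1969. On bipartite graphs with m ≥ n edges the running time is Õ(n^{3/2} m^{1/2}). This improves polynomially on the O(mn + n² log n) Hungarian bound whenever m ≥ n^{1+Ω(1)}. The algorithm is combinatorial and always returns an exact optimum with a dual certificate.

## 1. Introduction

The assignment problem asks for a minimum-cost perfect matching in a bipartite graph with n vertices on each side and m edges. We study its *strongly polynomial* complexity: the number of arithmetic operations must not depend on the size or precision of the costs.

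### Previous results

The Hungarian method is due to Kuhn [Kuh]. Dinic and Kronrod [DK] obtained O(n³) time in 1969. Edmonds and Karp [EK] and Tomizawa [Tom] reduced the problem to n runs of Dijkstra's algorithm, which take O(mn + n² log n) time with the heaps of Fredman and Tarjan [FT]. See [DPS] for the history. Karczmarz, Nadara and Sokołowski [KNS] record Õ(mn) as the best known strongly polynomial bound, and I know of no later improvement.

For integer costs of magnitude at most W, faster algorithms are known. Gabow and Tarjan [GT] achieve O(m√n log(nW)), and Chen et al. [CKL+] achieve m^{1+o(1)} log W. These bounds do not apply to real costs, and they give no improvement once log W is about n. Approximation schemes such as [DPS] accept real weights but do not find the optimum.

The analogous barriers for shortest paths have recently fallen. Fineman [Fin] beat Bellman–Ford for real weights, and Hair, Li, Li and Zhang [HLLZ] reached m^{1+o(1)}. Real all-pairs shortest paths can now be solved in truly subcubic time [APSP]. These results do not give a polynomial speedup of the Hungarian method, whose n shortest path computations depend on one another and already take near-linear time each.

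### New results

Real numbers may be added, subtracted, compared and halved at unit cost.

**Theorem 1.** There is a strongly polynomial Las Vegas algorithm that, given a bipartite graph with n + n vertices, m edges and real costs, finds a minimum-cost perfect matching and an optimal dual solution, or reports that there is no perfect matching. Its expected running time is

$$O\big(n^{3/2}\,(m+n\log n)^{1/2}\,\log^5 n\big),$$

which is at most O(n^{2.5} log⁵ n).

The same bound follows for maximum-weight bipartite matching. Take two copies of the graph and join the two copies of each vertex by an edge of weight zero.

Theorem 1 comes from a real-cost analogue of the Hopcroft–Karp tradeoff.

**Theorem 2.** Given an n × n real cost matrix and ε ∈ [1/n, 1], one can find, in expected time O(ε⁻¹ n² log¹⁰ n), a feasible dual solution and a matching of at least (1 − ε)n edges that are tight for it.

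Feasibility and tightness in Theorem 2 are exact. Only the size of the matching is approximate.

### The idea

Chakraborty, Fischer, Lachish and Yuster [CFLY] solve a parametric family of shortest path problems in two phases. They precompute Johnson potentials [Joh] for a few members of the family and combine them vertex by vertex, by linear interpolation. The result serves as advice that makes every other member solvable by Dijkstra's algorithm alone.

Our algorithm has two similar ingredients, applied to a family of sparse subgraphs of one assignment instance.

1. **Advice.** A recursively computed solution with a larger ε lets us solve any subgraph containing its matching with Õ(εn) runs of Dijkstra's algorithm. We solve Õ(1/ε) random subgraphs with Õ(n/ε) edges each. They are chosen so that every edge of the full instance is violated by few of the resulting potentials.

2. **Combining potentials.** We combine these potentials vertex by vertex. Averaging would fail, because a single violation can be arbitrarily large, so we use quantiles instead.

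The potentials also reveal a numerical scale. Let γ be the precision to which they agree on all but a small set of vertices. After a recursive call on that small set, ordinary cost scaling solves the instance to precision γ/poly(n). At this finer precision the potentials disagree on many vertices, by the choice of γ. We show that this forces the graph of nearly tight edges to have a small separator. We discard the separator and recurse on the pieces.

Several tools come from elsewhere. The subgraphs are chosen by Clarkson's iterative reweighting [Cla], which Assadi [Ass] used for approximate matching. Lemma 4 is Bertsekas's auction [Ber], stopped early in the manner of [GT, OA]. Setting aside edges of large reduced cost after an approximate solve goes back to Tardos [Tar]. The separator is found by ball growing [LR], and potentials are glued along a topological order as in [BNW].

## 2. Preliminaries

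An *instance of order n* has a set R of n rows, a set C of n columns, and a real cost c(ij) for every edge ij ∈ R × C. Put V = R ∪ C. The letter i always denotes a row and j a column.

A *potential* is a function π: V → ℝ. Its *span* is max π − min π, and its *reduced costs* are

$$c^\pi(ij)=c(ij)-\pi(i)+\pi(j).$$

An edge is *violated* if its reduced cost is negative, and *tight* if it is zero. A potential is *feasible* if it violates no edge.

The *deficiency* of a matching M is n − |M|. An *s-solution* is a pair (π, M) in which π is feasible and M is a matching of tight edges with deficiency at most s. In that case M has minimum cost among all matchings covering the same vertices. In particular, a 0-solution is an optimal primal–dual pair. We use the same terms for subgraphs.

The *residual digraph* of M has an arc j → i of length c(ij) for every edge ij, and an arc i → j of length −c(ij) for every ij ∈ M. The potential π is feasible and tight on M exactly when π(v) ≤ π(u) + length(u → v) for every residual arc.

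**Lemma 3.** Let (π, M) be an s-solution of a subgraph with vertex set V and e edges.

(a) In time O((s + 1)(e + n log n)) one can find a 0-solution of the subgraph, or determine that it has no perfect matching.

(b) Let π\*(v) be the minimum length of a residual path ending at v, where the empty path is allowed. Then (π\*, M) is an s-solution, and π\* can be computed in time O(e + n log n). It satisfies −span(π) ≤ π\* ≤ 0. If c ≥ 0, then also π\* ≥ −c(M).

(c) Call π\* *canonical*. For a fixed cost matrix, at most (n + 1)^{2n} canonical potentials arise over all subgraphs and matchings.

*Proof.* Part (a) is the Hungarian method [EK, Tom, FT]. Run Dijkstra's algorithm with reduced lengths from an uncovered column. If no uncovered row is reachable, there is no perfect matching. Otherwise let x be the distance to the nearest one, add min(dist(v), x) to each π(v), and augment along a shortest path. Repeat at most s times.

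For (b), shortest path distances satisfy the arc inequalities, and π allows them to be computed by one run of Dijkstra's algorithm. A path from u to v has length at least π(v) − π(u). When c ≥ 0, a simple path also has length at least −c(M).

For (c), π\* is determined by a shortest path forest whose roots have value 0. Each of the 2n vertices is a root or has one of n possible parents. ∎

**Lemma 4 (one scaling phase).** Let α > 0 and let L be a positive integer. Suppose π is feasible, and some matching of deficiency at most D has all its reduced costs at most 2α. This matching need not be known. In time O(n²L) one can find a feasible π′ with |π′ − π| ≤ (L + 1)α, and a matching of deficiency at most D + 3n/L whose reduced costs under π′ are at most α.

*Proof.* Start with the empty matching and column prices q(j) = 0. Throughout, define

$$p(i)=\min\Big(L\alpha,\ \min_j\big(c^\pi(ij)+q(j)\big)\Big).$$

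While some uncovered row i has p(i) < Lα, choose a column j attaining the minimum. Match i to j, evicting the previous partner of j, and increase q(j) by α.

Prices never exceed (L + 1)α, so there are O(nL) steps. Each takes O(n) time, and a row that reaches p(i) = Lα need not be examined again.

At the end, let π′ be π + p on rows and π + q on columns. It is feasible by the definition of p. A matched edge has reduced cost at most α, because p(i) has not decreased since the edge was chosen and q(j) has increased exactly once.

Let D′ be the final deficiency. Uncovered rows have p = Lα, uncovered columns have q = 0, and matched edges have p(i) − q(j) ≥ −α. Hence

$$\sum p-\sum q\ \ge\ D'L\alpha-n\alpha .$$

The edges of the promised matching have p(i) − q(j) ≤ 2α. Since p ≤ Lα and q ≥ 0 everywhere,

$$\sum p-\sum q\ \le\ DL\alpha+2n\alpha .$$

Therefore D′ ≤ D + 3n/L. ∎

We also use the following result of Hopcroft and Karp [HK]. In an unweighted bipartite graph on n + n vertices, a matching of size within n/L of the maximum can be found in O(n²L) time.

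## 3. The recursive algorithm

Let N ≥ 2 be the order of the original instance. Fix

$$\ell=\lceil\log_2N\rceil,\qquad \kappa=10^6\ell,\qquad \sigma=\frac1{400\kappa}.$$

The procedure **Solve**(c, ε) has the following specification.

- **Input.** An instance of order n ≤ N with c ≥ 0, a designated perfect matching called the *diagonal*, and ε > 0. Let ζ be the largest cost on the diagonal.
- **Output.** An εn-solution whose potential is canonical and has span at most n⁴ζ.

The span bound is needed to glue solutions together. By Lemma 3(b), it suffices to construct any εn-solution with this span and then make it canonical.

If ε ≥ 1, return the zero potential and the empty matching. Otherwise put

$$L=\Big\lceil\frac{\kappa\ell}{\sigma\varepsilon}\Big\rceil,\qquad T=10L\ell,\qquad b=\lceil8\sigma n\rceil,\qquad k=\frac{\varepsilon b}{\kappa}.$$

If n ≤ L, solve the instance exactly by Lemma 3, in time O(n³) = O(n²L). The optimal matching costs at most nζ, so the canonical potential has span at most nζ.

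From now on n > L. In particular n > 10⁶, L ≥ 1000ℓ, σn ≥ 1, and

$$b\le 9\sigma n\le n/40 .$$

The procedure has six steps. We prove that it meets its specification provided its recursive calls do. Termination is proved in Section 4.

### Step 1. Use advice to solve many sparse instances

Call Solve(c, 4ε/σ). We refer to the result as the *advice*.

**Lemma 5.** Given the advice, in expected time O(n²ℓ⁹/ε) one can find potentials π_1, …, π_T and perfect matchings M_1, …, M_T such that:

1. every edge of M_t is tight under π_t;
2. every edge of the instance is violated by at most T/L of the potentials;
3. every π_t has span at most nζ.

*Proof.* Give each edge a *multiplicity*, initially 1. Round t proceeds as follows.

Draw Q = 20Lnℓ edges independently, with probabilities proportional to their multiplicities. Form the subgraph consisting of these edges, the diagonal and the advice matching. The advice is a (4εn/σ)-solution of this subgraph. Use Lemma 3 to obtain a canonical 0-solution (π_t, M_t) of the subgraph.

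Now scan all n² edges. If the edges violated by π_t carry more than a 1/(4L) fraction of the total multiplicity, repeat the round. Otherwise double their multiplicities and go to the next round.

Consider a fixed potential whose violated edges carry more than that fraction. The sample misses all of them with probability at most e^{−Q/(4L)} = e^{−5nℓ}. The potential π_t violates no sampled edge. By Lemma 3(c), an attempt therefore fails with probability at most

$$(n+1)^{2n}e^{-5n\ell}\le 2^{4n\ell}e^{-5n\ell}\le\tfrac12 .$$

Property 1 holds by construction. The subgraph contains the diagonal, so c(M_t) ≤ nζ, and Lemma 3(b) gives property 3.

Suppose an edge is violated in x rounds. Its final multiplicity is at most the total, so 2^x ≤ n²(1 + 1/(4L))^T. Hence x ≤ 2ℓ + T/(2L) ≤ T/L, which is property 2.

We have Q = O(nℓ⁴/ε), and also Q = O(n²ℓ) because L < n. The advice has deficiency O(ℓεn). Each attempt therefore takes O(n²ℓ⁵) time, including sampling. There are T = O(ℓ⁴/ε) rounds. ∎

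Below, Pr refers to a uniformly random index t ∈ {1, …, T}. It is only a notation for counting.

### Step 2. Find the scale and combine the potentials

For r, v ∈ V, let the *width* w(r, v) be the length of a shortest closed interval that contains π_t(v) − π_t(r) with probability at least 9/10. Let γ_r be the (b + 1)-st largest of the 2n numbers w(r, v), and put

$$\gamma=\min_{r\in V}\gamma_r .$$

Let r₀ attain the minimum. Then:

- **(W1)** At most b vertices v have w(r₀, v) > γ.
- **(W2)** For every r ∈ V, more than b vertices v have w(r, v) ≥ γ.

All widths can be computed by sorting, in time O(n²T log T).

Add a constant to each π_t so that π_t(r₀) = 0. This changes no reduced cost and no width. Now |π_t| ≤ nζ, and γ ≤ 2nζ.

Define a potential ψ as follows. For a row i, let ψ(i) be the (4T/5)-th smallest of the values π_t(i). For a column j, let ψ(j) be the (4T/5)-th largest of the values π_t(j). Then |ψ| ≤ nζ, and

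$$\Pr[\pi_t(i)>\psi(i)]\le\tfrac15<\Pr[\pi_t(i)\ge\psi(i)],\qquad 
\Pr[\pi_t(j)<\psi(j)]\le\tfrac15<\Pr[\pi_t(j)\le\psi(j)].\tag{1}$$

**Lemma 6.** Every edge satisfies c^ψ(ij) ≥ −min(w(r₀, i), w(r₀, j)).

*Proof.* Let I be an interval of length w(r₀, j) that contains π_t(j) with probability at least 9/10. By (1), I contains a number that is at most ψ(j). So every point of I is at most ψ(j) + w(r₀, j).

Since 1/10 + 1/L ≤ 1/5, (1) and Lemma 5 give an index t such that π_t(i) ≥ ψ(i), π_t(j) ∈ I, and π_t does not violate ij. Then

$$\psi(i)\le\pi_t(i)\le c(ij)+\pi_t(j)\le c(ij)+\psi(j)+w(r_0,j).$$

The bound with w(r₀, i) follows by exchanging rows and columns and negating all potentials. ∎

### Step 3. Repair the large violations

Using (W1), choose R′ ⊆ R and C′ ⊆ C, each of size b, that together contain every v with w(r₀, v) > γ. By Lemma 6, c^ψ ≥ −γ outside R′ × C′. On R′ × C′ define

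$$a(ij)=\min\big(0,\,c^\psi(ij)\big)\in[-2n\zeta,\,0].$$

Call Solve(a + 2nζ, ε/κ) with an arbitrary diagonal, and subtract 2nζ from the returned row potentials. This gives a k-solution (y, M′) of the instance a, which has order b. By Lemma 3(b), y has span at most 2n²ζ + 2nζ.

Since a ≤ 0, feasibility gives y(i) ≤ y(j) for all i ∈ R′ and j ∈ C′. Add a constant to y so that its largest row value is 0. Then y ≤ 0 on rows and y ≥ 0 on columns. Extend y by zero to V, and put

$$\chi=\psi+y .$$

On R′ × C′ we have c^χ ≥ a^y ≥ 0. Elsewhere c^χ ≥ c^ψ ≥ −γ. Thus

$$c^\chi\ge-\gamma\quad\text{on all edges},\qquad |\chi|\le5n^2\zeta.\tag{2}$$

Let M₀ consist of the edges of M′ with c^ψ < 0. They are tight under χ. Every other edge ij of M′ has y(i) = y(j), so both values are zero. Consequently,

$$\chi(v)=\psi(v)\ \text{ for all but at most }2k\text{ of the vertices not covered by }M_0.\tag{3}$$

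**Lemma 7.** There is a matching M of deficiency at most 4k + 2n/L whose total reduced cost c^χ(M) is at most 0.

*Proof.* Among the matchings that cover every vertex of M₀ and satisfy c^χ(M) ≤ 0, choose one of maximum size. Such matchings exist, since M₀ is one. Let x be the deficiency of M.

For each t, the symmetric difference of M and M_t contains x vertex-disjoint augmenting paths for M. Their ends are exactly the x uncovered rows and the x uncovered columns. Call such a path P, with ends i and j, *good* if

- π_t violates no edge of P ∩ M,
- π_t(i) ≤ χ(i), and
- π_t(j) ≥ χ(j).

Suppose P is good. Under π_t, its M_t-edges are tight and its M-edges have nonnegative reduced cost. The potentials of the inner vertices cancel, so

$$c(P\cap M_t)-c(P\cap M)\ \le\ \pi_t(i)-\pi_t(j)\ \le\ \chi(i)-\chi(j).$$

This says that augmenting along P does not increase c^χ(M). Augmenting also keeps every covered vertex covered, which contradicts the choice of M.

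So for every t, none of the x paths is good. We now average over t. By Lemma 5, on average at most n/L edges of M are violated. By (1) and (3), on average at most 2k + 2x/5 of the 2x ends fail their condition. Hence

$$x\le n/L+2k+2x/5,$$

which gives x ≤ 4k + 2n/L. ∎

**The case γ = 0.** By (2), χ is feasible, so the matching of Lemma 7 is tight. Apply the Hopcroft–Karp result to the tight edges. It finds a matching of deficiency at most 4k + 3n/L ≤ εn. The span of χ is at most 10n²ζ ≤ n⁴ζ. Make this solution canonical and return it.

From now on γ > 0.

### Step 4. Refine the precision

Subtract γ from χ on every row. By (2), the result is feasible. The matching of Lemma 7 now has total reduced cost at most nγ, so each of its edges has reduced cost at most nγ.

Apply Lemma 4 successively with α = nγ, nγ/2, …, nγ/2^{8ℓ}. Write ζ′ = nγ/2^{8ℓ} for the last value, and note that ζ′ ≤ γ/n⁷. We obtain a feasible potential ρ and a matching F with

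$$0\le c^\rho(ij)\le\zeta'\qquad(ij\in F).$$

The deficiency D of F satisfies

$$D\le4k+\frac{2n}L+(8\ell+1)\frac{3n}L\le4k+\frac{29\ell n}{L}.\tag{4}$$

Using L + 1 ≤ n and γ ≤ 2nζ, we also have

$$|\rho|\le5n^2\zeta+\gamma+2(L+1)n\gamma\le5n^3\zeta.\tag{5}$$

This step takes O(n²Lℓ) time.

### Step 5. Find a separator

Put β = n⁵ζ′, so that β ≤ γ/n². Call an edge *short* if c^ρ(ij) ≤ β. All edges of F are short.

For each t, let Δ_t = π_t − ρ. Then

$$c^{\pi_t}(ij)=c^\rho(ij)-\Delta_t(i)+\Delta_t(j).\tag{6}$$

Sort the 2n vertices by Δ_t, and cut the list wherever two consecutive values differ by more than β. Let K_t be the block containing the n-th vertex. The values of Δ_t on K_t differ by at most 2nβ.

Define the *level* λ_t(v) to be −1, 0 or 1 according as v lies below, in or above K_t. Each of the levels −1 and 1 contains at most n vertices. Put

$$d(u,v)=\Pr[\lambda_t(u)>\lambda_t(v)].$$

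The function d satisfies the directed triangle inequality. It can be computed in O(n²T) time.

**Lemma 8.**

(a) Every short edge ij has d(i, j) ≤ 1/L.

(b) The sum of d(j, i) over all ij ∈ F is at most 2D + 2n/L.

(c) For every r ∈ V, more than b vertices v satisfy d(r, v) + d(v, r) ≥ 1/80.

*Proof.* (a) If λ_t(i) > λ_t(j), then Δ_t(i) − Δ_t(j) > β. By (6), π_t then violates the short edge ij. By Lemma 5 this has probability at most 1/L.

(b) Fix t, and let Z be either {λ_t ≥ 0} or {λ_t ≥ 1}. Every edge ij of M_t is tight under π_t, and ρ is feasible, so (6) gives Δ_t(i) ≥ Δ_t(j). Thus M_t matches every column of Z to a row of Z. In particular, Z has at least as many rows as columns.

Let A⁺ be the number of edges of F whose only end in Z is the column, and A⁻ the number whose only end in Z is the row. Since F leaves D rows uncovered, A⁺ ≤ A⁻ + D. As in (a), every edge counted by A⁻ is violated by π_t.

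Every edge ij ∈ F with λ_t(j) > λ_t(i) is counted by A⁺ for at least one of the two choices of Z. Summing over both choices and averaging over t proves (b).

(c) Note that d(r, v) + d(v, r) = Pr[λ_t(r) ≠ λ_t(v)].

First suppose Pr[λ_t(r) ≠ 0] ≤ 1/20. By (W2), more than b vertices v have w(r, v) ≥ γ. Fix one of them. Whenever r and v both lie in K_t, the number π_t(v) − π_t(r) is within 2nβ of ρ(v) − ρ(r). Since 4nβ < γ, the definition of width shows that this happens with probability less than 9/10. Hence Pr[λ_t(r) = 0 and λ_t(v) ≠ 0] > 1/20.

Now suppose Pr[λ_t(r) ≠ 0] > 1/20. Whenever λ_t(r) ≠ 0, at least n vertices have a level different from that of r. Hence

$$\sum_v\Pr[\lambda_t(r)\ne\lambda_t(v)]>n/20 .$$

The terms smaller than 1/80 contribute at most n/40 in total, and every term is at most 1. So more than n/40 ≥ b terms are at least 1/80. ∎

**Lemma 9.** Given d, in O(n²) time one can partition F into sets S, F_1, …, F_g, with F_1, …, F_g nonempty, such that:

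1. D + |S| ≤ σεn;
2. |F_h| ≤ (1 − 2σ)n for every h;
3. if a short edge joins a row of F_h to a column of F_{h′}, then h ≤ h′.

*Proof.* **An auxiliary digraph.** Build an unweighted digraph Γ, starting from the vertex set V. Add an arc i → j for every short edge ij. For every ij ∈ F, add a directed path from j to i with 1 + ⌊L·d(j, i)⌋ arcs and new inner vertices.

By Lemma 8(b), Γ has at most 4n + 2LD ≤ n³ vertices. It has O(n²) arcs. By Lemma 8(a) and the triangle inequality,

$$\operatorname{dist}_\Gamma(u,v)\ge L\,d(u,v)\qquad(u,v\in V).$$

By Lemma 8(c), each r ∈ V has more than b/2 vertices v with d(r, v) ≥ 1/160, or more than b/2 with d(v, r) ≥ 1/160. Call r *forward* in the first case and *backward* otherwise. A ball of radius less than L/160 around r, grown in the direction of r, therefore contains at most 2n − b/2 vertices of V. This remains true in every subgraph of Γ.

**Ball growing.** Put θ = 1000ℓ/L ≤ 1 and X = ∅. While more than 2n − b/2 vertices of V remain, do the following.

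- Choose a remaining r ∈ V. In the remaining graph, grow breadth-first balls B_0 = {r}, B_1, … in the direction of r.
- Stop at the first x with |B_{x+1}| ≤ (1 + θ)|B_x|.
- Add B_{x+1} ∖ B_x to X, and delete B_{x+1}.

At the stopping radius, 2^{θx} ≤ (1 + θ)^x ≤ |B_x| ≤ 2^{3ℓ}. So x ≤ 3L/1000 < L/160. Only arcs incident to deleted vertices are scanned, so the total time is O(n²). The chosen balls B_x are disjoint, so

$$|X|\le\theta\,(4n+2LD)=4000\ell n/L+2000\ell D .$$

Consider a strongly connected component of Γ − X. If it meets a chosen ball, take the first such ball. When that ball was chosen, the whole component was still present, and X blocked all arcs out of the ball or all arcs into it. So the component lies inside that ball. If it meets no chosen ball, it lies in the final remainder. In both cases it contains at most 2n − b/2 vertices of V.

**The partition.** Let S consist of the edges of F whose path in Γ, including its ends, meets X. These paths are disjoint, so |S| ≤ |X|.

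For every other edge ij ∈ F, the arc i → j and the path from j to i form a cycle in Γ − X. Group these edges by strongly connected component, and number the groups in topological order. This gives property 3. Each group has at most n − b/4 ≤ (1 − 2σ)n edges, which is property 2.

Finally, use (4) together with k ≤ 9σεn/κ and 1/L ≤ σε/(κℓ):

$$D+|S|\ \le\ 2001\ell D+\frac{4000\ell n}{L}\ \le\ 10^4\ell k+\frac{10^5\ell^2n}{L}\ \le\ 0.09\,\sigma\varepsilon n+0.1\,\sigma\varepsilon n .$$

This proves property 1. ∎

### Step 6. Solve the pieces and glue them

For each h, form the instance on the rows and columns of F_h, with costs c^ρ and diagonal F_h. Its costs are nonnegative and its diagonal costs are at most ζ′. Call Solve on it with accuracy (1 − σ)ε, and let (y_h, M^{(h)}) be the result.

Put Y = n⁴ζ′, so that β = nY. By the specification and Lemma 3(b), y_h takes values in [−Y, 0]. Define

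- z(v) = y_h(v) + hY if v belongs to piece h;
- z(i) = 0 for a row in no piece;
- z(j) = β for a column in no piece.

Since g ≤ n, all values of z lie in [0, β].

We claim that ρ + z is feasible. The reduced cost of an edge ij is c^ρ(ij) − z(i) + z(j), where c^ρ(ij) ≥ 0. There are four cases.

- If ij is not short, then c^ρ(ij) > β ≥ z(i) − z(j).
- If i or j lies in no piece, then z(i) ≤ z(j).
- If both lie in piece h, the claim is the feasibility of y_h.
- Otherwise ij is short and joins different pieces. By Lemma 9, i lies in a piece h and j in a later piece. Hence z(i) ≤ hY ≤ z(j).

The union of the matchings M^{(h)} is tight under ρ + z. Its deficiency is at most

$$D+|S|+(1-\sigma)\varepsilon\sum_h|F_h|\ \le\ \varepsilon n .$$

By (5), the span of ρ + z is at most 10n³ζ + β. Since β ≤ γ ≤ 2nζ, this is at most n⁴ζ. Make this solution canonical and return it. The specification is met.

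## 4. Running time

### Proof of Theorem 2

Give a call of order n and accuracy ε the *weight* μ = n²/ε. A call with ε ≥ 1 takes O(n) time, which we charge to its parent. Every other call takes expected time O(ℓ⁹μ), not counting its recursive calls. Step 1 dominates this bound.

The recursive calls have the following weights.

| Step | Order | Accuracy | Total weight |
|---|---|---|---|
| 1 | n | 4ε/σ | (σ/4)μ |
| 3 | b ≤ 9σn | ε/κ | at most 81σ²κμ ≤ (σ/4)μ |
| 6 | each at most (1 − 2σ)n, with sum at most n | (1 − σ)ε | at most μ(1 − 2σ)/(1 − σ) ≤ (1 − σ)μ |

So the children of a call have total weight at most (1 − σ/2)μ, whatever the random choices. The total weight of the recursion tree is therefore at most 2/σ = O(ℓ) times the weight of its root. The expected running time is O(ℓ¹⁰N²/ε).

The root has weight at most N³, and every call that recurses has weight greater than 1. Hence the recursion terminates, with depth O(ℓ/σ) = O(ℓ²).

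For an arbitrary real matrix, first subtract the minimum entry from all entries and choose any diagonal. Afterwards, add that minimum to the row potentials. ∎

### Proof of Theorem 1

Shift the costs so that they lie in an interval [0, W]. This does not change which perfect matchings are optimal. Complete the graph with *artificial* edges of cost U = nW + 1.

Put m′ = m + n log n, and choose ε ∈ [1/n, 1] within a factor of two of min(1, ℓ⁵√(n/m′)). If ε = 1, just run the Hungarian method, which is then within the claimed bound. Otherwise Theorem 2 gives a solution (π, M) of some deficiency s ≤ εn.

Suppose the original graph has a perfect matching. Its edges with both ends covered by M miss at most s of the rows covered by M. Completing these edges arbitrarily gives a matching on the vertices of M of cost at most nW + sU < (s + 1)U. Since M has minimum cost on its vertex set, it contains at most s artificial edges.

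So if M has more than s artificial edges, report that there is no perfect matching. Otherwise delete them. This leaves a 2εn-solution of the original graph, and Lemma 3(a) finishes the computation. The total expected time is

$$O\big(\ell^{10}n^2/\varepsilon+\varepsilon n\,m'\big)=O\big(\ell^5\,n^{3/2}\sqrt{m'}\big).$$

It remains to check that all numbers have polynomial bit length when the input is rational. Besides addition, subtraction and comparison, the algorithm applies only two operations to costs and potentials. It multiplies by O(ℓ)-bit integers, which is done by repeated addition, and it halves 8ℓ times in Step 4.

*Denominators.* Every call returns a canonical potential, whose values are signed sums of that call's input costs. So new denominators pass from a call to its descendants but never back up. The depth is O(ℓ²), so every cost and potential has a denominator dividing 2^{O(ℓ³)} times the common denominator of the input.

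*Magnitudes.* Within one call, every number is at most N^{O(1)} times the largest input cost of that call. For Steps 2–6 this follows from the bounds already proved. In Lemma 3(a), each increment x is the original length of an augmenting path, plus the potential of an uncovered column, minus that of an uncovered row. This last difference never grows, because uncovered rows always receive the full increment. Over the whole recursion, magnitudes therefore grow by a factor of at most N^{O(ℓ²)}.

The multiplicities in Step 1 have O(ℓ) bits, and the accuracy parameters have polylogarithmically many bits. Hence the algorithm is strongly polynomial. ∎

**Remarks.** Halving can be avoided by storing each number together with a power-of-two denominator, at polylogarithmic overhead. The Õ(n^{2.5}) bound therefore also holds with only addition, subtraction and comparison of reals. Randomness is used only for the sampling in Lemma 5. The constants and logarithmic factors have not been optimized. The result does not improve on the Hungarian method when m = Õ(n), and it leaves open a deterministic truly subcubic bound.
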